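\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}

\title{Exact MAX-CUT on Weighted Graphs\\ with Few Negative Eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that weighted MAX-CUT can be solved exactly in polynomial time whenever the weight matrix has a bounded number of negative eigenvalues.
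With $k$ negative eigenvalues and input length $N$, the running time is $N^{O(k^2\log k)}$.
Earlier algorithms under this hypothesis were approximate or pseudo-polynomial, and earlier exact algorithms needed bounded \emph{rank}.
The result extends to maximum bisection and to weighted 2CSPs over arbitrary alphabets.
For the corresponding Ising models and Markov random fields, we also sample from the Gibbs distribution and approximate the partition function in polynomial time, at every temperature and with arbitrary external fields.
Our algorithm guesses the leading digits of a few partial derivatives at the optimum and then runs the ellipsoid method.
\end{abstract}

\section{Introduction}

The number of eigenvalues of the wrong sign is a basic measure of how far a quadratic optimization problem is from being convex.
When this number is small, one can search through the offending eigenspace and treat the remaining directions by convex programming.
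This gives approximation schemes for indefinite quadratic programming \cite{Vav92,DP26} and for MAX-CUT \cite{AHRS25}.

The running time of these schemes is polynomial in $1/\eps$.
With weights written in binary, an exact solution requires an exponentially small $\eps$.
For continuous problems the resulting cost appears unavoidable: minimizing a quadratic function with a single negative eigenvalue is NP-hard \cite{PV91}, even over a box \cite{CX26}.
For MAX-CUT, exact polynomial-time algorithms are known when the weight matrix has bounded rank \cite{AFLS01,BN11,HCR21}, that is, when there are few eigenvalues of \emph{either} sign.
The following question lies between these results.
\begin{quote}
\centering
\emph{Can weighted MAX-CUT be solved exactly in polynomial time if only the number of negative eigenvalues is bounded?}
\end{quote}
With one negative eigenvalue the problem reduces to minimum cut.
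To our knowledge, its complexity was unknown already for two.

We write $\ind_+(Q)$ for the number of positive eigenvalues of a symmetric matrix $Q$, counted with multiplicity.
Maximizing the cut in a graph with weight matrix $W$ means maximizing a function with quadratic part $-W$, so the parameter in the question is $\ind_+(-W)$.
Throughout, $k\ge 2$ is an integer and $N$ is the length of the input, with all numbers written in binary.

\paragraph{Our Contributions.}
We answer the question affirmatively.
Our first result is a deterministic algorithm that finds a maximum cut in time $N^{O(k^2\log k)}$ when $W$ has at most $k$ negative eigenvalues.
There is no restriction on the rank of $W$ or on the sizes of its eigenvalues.
The same algorithm solves weighted 2CSPs, with an exponent that does not depend on the alphabet size.

Our second result concerns counting.
Under the same hypothesis, the naive mean-field approximation to the partition function is correct up to a factor $N^{O(k^2\log k)}$, at every temperature.
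Together with the first result, this gives polynomial-time algorithms for sampling and approximate counting for each fixed $k$.
As far as we know, these are new even for polynomially bounded weights.

\paragraph{Our Techniques, in Brief.}
An optimal solution can be sensitive to exponentially small displacements in the offending eigenspace, so a net of that space is too large to search.
We search over \emph{local fields} instead.
These are the partial derivatives of the objective at the optimum, and we need each of them only up to a small \emph{relative} error.
There are polynomially many choices for such a value, whatever its order of magnitude.
We prove that $O(k^2\log k)$ well-chosen fields cut out a polytope on which the gradient always has positive inner product with the direction to the optimum.
The objective need not be concave on this polytope, but the ellipsoid method still finds the optimum.

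\subsection{Results}

\paragraph{Quadratic Optimization over the Hypercube.}
Every quadratic function on $\{0,1\}^n$ has a representation with zero diagonal.
We allow any nonnegative diagonal.

\begin{theorem}[Quadratic optimization]\label{thm:cube}
Let $Q$ be a rational symmetric $n\times n$ matrix with nonnegative diagonal and $\ind_+(Q)\le k$, and let $c$ be a rational vector.
A maximizer of $x^\top Qx+c^\top x$ over $\{0,1\}^n$ can be found deterministically in time $N^{O(k^2\log k)}$.
\end{theorem}

The condition on the diagonal cannot be dropped unless $\mathrm{P}=\mathrm{NP}$.
The function $-(a^\top x-t)^2$ has no positive eigenvalue, and maximizing it decides Subset Sum.

The exponent must also grow with $k$.
Das et al.\ \cite{DFG26} show that, under the Exponential Time Hypothesis, $\|Ux\|_2^2$ cannot be maximized over $\{0,1\}^n$ for $k\times n$ matrices $U$ in time $\rho(k)N^{o(k)}$, for any computable $\rho$.
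This problem is a special case of Theorem~\ref{thm:cube}.
We do not close the gap between the exponents $k$ and $k^2\log k$, and we have not tried to optimize constants.

\paragraph{MAX-CUT with Few Negative Eigenvalues.}

\begin{theorem}[Exact MAX-CUT]\label{thm:maxcut}
Let $W$ be a rational symmetric matrix with zero diagonal and at most $k$ negative eigenvalues.
Its entries may have either sign.
A maximum cut of the graph with edge weights $W$ can be found deterministically in time $N^{O(k^2\log k)}$.
If the weights are nonnegative, the same holds for the maximum cut with sides of prescribed sizes, and in particular for maximum bisection.
\end{theorem}

Table~\ref{tab:compare} compares this with earlier work.
For polynomially bounded integer weights, the schemes of \cite{Vav92,DP26,AHRS25} already give exact solutions in polynomial time for fixed $k$.
Theorem~\ref{thm:maxcut} replaces their polynomial dependence on the weights by a polynomial dependence on the number of bits.

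\begin{table}[ht]
\centering
\caption{Spectral conditions for weighted MAX-CUT. The two rows with a threshold refer to nonnegative weights and the normalized adjacency matrix.}
\label{tab:compare}
\medskip
\begin{tabular}{|c|c|c|c|}
\hline
Paper & Parameter $k$ & Guarantee & Runtime\\
\hline
\cite{GS11} & eigenvalues $\le-\eps$ & error $O(\eps)$ & $N^{O(k/\eps^2)}$\\
\cite{AHRS25} & eigenvalues $\le-\eps$ & error $O(\eps)$ & $(1/\eps)^{O(k)}\,\widetilde O(N)$\\
\cite{Vav92,DP26} & negative eigenvalues & error $O(\eps)$ & $\mathrm{poly}(N,1/\eps)$ for fixed $k$\\
\cite{BN11,HCR21} & rank & exact & $N^{O(k)}$\\
\hline
This work & negative eigenvalues & exact & $N^{O(k^2\log k)}$\\
\hline
\end{tabular}
\end{table}

\paragraph{General 2CSPs.}
A weighted 2CSP on $n$ variables with alphabet $[q]$, $q\ge2$, has objective
\[
f(\sigma)=\sum_{i<j}\varphi_{ij}(\sigma_i,\sigma_j)+\sum_i\varphi_i(\sigma_i),\qquad \sigma\in[q]^n ,
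\]
with real payoffs $\varphi_{ij}$ and $\varphi_i$.
Its \emph{label-extended matrix} is the symmetric $nq\times nq$ matrix $M$ with zero diagonal blocks and $M_{(i,a),(j,b)}=\varphi_{ij}(a,b)/2$ for $i<j$.

\begin{theorem}[Exact 2CSPs]\label{thm:csp}
If the payoffs are rational and $\ind_+(M)\le k$, an optimal assignment can be found deterministically in time $N^{O(k^2\log k)}$.
\end{theorem}

\paragraph{Counting and Sampling.}
The partition function of a weighted 2CSP is $Z=\sum_\sigma e^{f(\sigma)}$, and its Gibbs distribution gives $\sigma$ probability $e^{f(\sigma)}/Z$.
The \emph{mean-field free energy} $F^*$ is the maximum of $\E_\nu f+\Ent(\nu)$ over product distributions $\nu$, where $\Ent$ is Shannon entropy in nats.

\begin{theorem}[Mean-field approximation]\label{thm:mf}
If $\ind_+(M)\le k$ and all payoffs have absolute value at most $w\ge2$, then
\[
0\le \ln Z-F^*\le O\bigl(k^2\log k\cdot\log(nq\log w)\bigr).
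\]
\end{theorem}

\begin{theorem}[Counting and sampling]\label{thm:count}
Suppose the payoffs are rational and $\ind_+(M)\le k$, and let $0<\eps<1$.
In randomized time $N^{O(k^2\log k)}\,\mathrm{poly}(1/\eps)$ one can sample from the Gibbs distribution up to total variation distance $\eps$, and compute a number that is within $\eps$ of $\ln Z$ with probability at least $3/4$.
\end{theorem}

These theorems cover every Ising model whose zero-diagonal interaction matrix $J$ has at most $k$ positive eigenvalues, since its label-extended matrix is $J\otimes\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$.
The hypothesis is unaffected by the temperature and the external fields.

\paragraph{Which Weighted Graphs Have Few Negative Eigenvalues?}
For unweighted graphs, a bound on the number of negative eigenvalues implies a bound on the rank \cite{Tor85}.
For weighted graphs it does not.
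Take distinct points $p_1,\dots,p_n\in\R^d$, an exponent $2<\alpha<4$, and weights $W_{ij}=\|p_i-p_j\|_2^\alpha$.
Then $z^\top Wz>0$ for every nonzero $z$ with $\sum_i z_i=0$ and $\sum_i z_ip_i=0$ \cite{Mic86}.
So $W$ has at most $d+1$ negative eigenvalues and rank at least $n-d-1$.

\begin{remark}
Irrational weights such as these can be handled to high precision.
Round the off-diagonal entries of $W$ to within $\delta/n$, obtaining a symmetric rational matrix $\widetilde W$.
Since $\widetilde W+\delta I\succeq W$, the matrix $\widetilde W+\delta I-\delta\one\one^\top$ has at most $k+1$ negative eigenvalues, and its diagonal is zero.
A maximum cut for it is within $\delta n^2$ of the optimum for $W$.
For fixed $k$, the running time is polynomial in $\log(1/\delta)$.
\end{remark}

\subsection{Techniques}

\paragraph{Pinning the Optimum.}
We sketch the proof of Theorem~\ref{thm:cube}.
Let $f(x)=x^\top Qx+c^\top x$, and perturb $c$ so that the maximizer $x^*$ is unique.
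Put $\omega(d)=-\ip{\nabla f(x^*),d}$.
For a point $y=x^*+d$ of the solid cube,
\[
\ip{\nabla f(y),x^*-y}=\omega(d)-2d^\top Qd .
\]
If this number is positive, the gradient at $y$ separates $y$ from $x^*$, as the ellipsoid method requires.
Call a nonzero $d$ \emph{critical} if the number is not positive, and call $\omega(d)$ the \emph{scale} of $d$.
Critical directions can occur at very different scales.
We want to remove all of them with a few linear inequalities.

Take a critical direction $d_1$ of smallest scale $s_1$, and impose $|d_1^\top Qd|\le s_1/(8k)$.
Among the critical directions that remain, take $d_2$ of smallest scale $s_2$, and continue.
The scales are nondecreasing, so the vectors $d_a/\sqrt{s_a}$ are almost orthogonal with respect to $Q$.
The form $Q$ is at least $1/2$ on each of them, so it is positive definite on their span.
The process therefore ends within $k$ steps, however many scales there are.

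\paragraph{Making the Inequalities Sparse.}
The algorithm cannot guess the vectors $d_a$.
We replace each of them by a vector $e_a$ that has $O(k\log k)$ nonzero entries and plays the same role.
To control $e_a^\top Qd$, it is then enough to control $O(k\log k)$ partial derivatives of $f$ up to relative error $1/(4k)$.

This step uses both the sign of the diagonal and the optimality of $x^*$.
Optimality bounds $Q$ from above on all vectors obtained from $d_a$ by shrinking coordinates or changing their signs.
After a diagonal rescaling, this bounds the positive part of $Q$ on the support of $d_a$.
Since the diagonal is nonnegative, the diagonal of the negative part is bounded by that of the positive part.
We can then remove coordinates one at a time at a small total cost.

\paragraph{From Optimization to Counting.}
Any nearly optimal assignment becomes the unique optimum after a small change of the linear term.
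Thus the nearly optimal assignments fall into polynomially many classes, according to the guess that finds them.
Within a class, the quadratic form is polynomially bounded on differences, even if the weights are exponentially large.
A net of the positive eigenspace is now affordable, and it gives Theorem~\ref{thm:mf}.
Our exact algorithm approximates $F^*$, and hence gives $Z$ up to a polynomial factor.
A random walk due to Sinclair and Jerrum \cite{SJ89} converts such estimates into a sampler.

\subsection{Related Work}

\paragraph{Bounded rank.}
Allemand, Fukuda, Liebling and Steiner \cite{AFLS01} maximize a positive semidefinite form of fixed rank over the hypercube by listing the vertices of a zonotope.
Indefinite forms of fixed rank are treated in \cite{CKM06,BN11,HCR21}.
Onn and Rothblum \cite{OR04} maximize convex functions of a few linear forms over polytopes with few edge directions.
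In all of these works the nonlinear part of the objective factors through a space of bounded dimension.
Under our hypothesis it need not.

\paragraph{Few eigenvalues of one sign.}
Vavasis \cite{Vav92} gave an approximation scheme for quadratic programming with a fixed number of negative eigenvalues.
Del Pia \cite{DP26} obtained such a scheme in the Turing model and allowed a fixed number of integer variables.
Algorithms based on threshold rank \cite{BRS11,GS11,AHRS25} count only the eigenvalues beyond a threshold, and their error grows with the threshold.
Anderson, Hopkins, Rajaraman and Steurer \cite{AHRS25} show that independent rounding loses little once the projection onto the top eigenspace is nearly fixed.
We use their argument in Lemma~\ref{lem:net} and in the proof of Theorem~\ref{thm:mf}.

\paragraph{Cutting planes without convexity.}
Cutting-plane methods have been used for star-convex functions \cite{LV16} and for variational inequalities satisfying the Minty condition \cite{AFSZ25}.
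The property that we establish on the guessed polytope is a strict form of that condition.

\paragraph{Ising models with few outlying eigenvalues.}
Bounds on the mean-field error appear in \cite{JKR19,Eld20}.
In particular, Eldan \cite{Eld20} obtains a bound that is linear in the rank of $J$ and logarithmic in $n\|J\|$.
Theorem~\ref{thm:mf} counts only positive eigenvalues and is doubly logarithmic in the weights, with a worse dependence on the count.
Koehler, Lee and Risteski \cite{KLR22} sample in time $(n\|J\|)^{O(k)}e^{O(\tau)}$, where $k$ counts the eigenvalues above a fixed threshold in $(0,1)$ and $\tau$ is the total magnitude of the negative eigenvalues.
See \cite{MS25} for models with one large negative eigenvalue.
Unlike \cite{KLR22}, we do not allow many small positive eigenvalues.
In exchange, our running time depends on $\|J\|$ and $\tau$ only through the input length.

\section{Preliminaries}\label{sec:prelim}

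For a symmetric matrix $Q$ we write $Q(u,v)=u^\top Qv$ and $Q(u)=Q(u,u)$.
Recall that $\ind_+(Q)$ is the largest dimension of a subspace on which $Q$ is positive definite.
Hence $\ind_+(U^\top QU)\le\ind_+(Q)$ for every matrix $U$.
The symbol $\log$ denotes the logarithm to base $2$.

\paragraph{Circuits.}
We treat all our problems in one framework.
Let $A$ be a totally unimodular matrix with $n$ columns and possibly no rows, and let $b$ be an integer vector.
Put
\[
P=\{x\in[0,1]^n: Ax=b\},\qquad X=P\cap\{0,1\}^n ,
\]
and assume $X\neq\emptyset$.
A \emph{circuit} is a nonzero vector of $\ker A$ with entries in $\{0,\pm1\}$ whose support is minimal among nonzero vectors of $\ker A$.
Let $\calG$ be the set of circuits.
We say that $g$ \emph{conforms} to $d$ if $g_id_i>0$ whenever $g_i\ne0$.

\begin{fact}[{\cite{Roc69}, \cite[Chapter 19]{Sch86}}]\label{fact:tu}
The vertices of $P$ are the points of $X$.
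Every $d\in\ker A$ is a nonnegative combination of circuits that conform to $d$.
\end{fact}

\begin{definition}[Admissible objective]
A function $f(x)=Q(x)+c^\top x$ is \emph{$k$-admissible} if $\ind_+(Q)\le k$ and $Q(g)\ge0$ for every $g\in\calG$.
\end{definition}

\paragraph{Local fields.}
The \emph{field} of $f$ at $y$ in direction $g$ is $h_y(g)=-\ip{\nabla f(y),g}$.
For all vectors $x,d,g$,
\begin{equation}\label{eq:expand}
f(x+d)=f(x)-h_x(d)+Q(d),\qquad h_{x+d}(g)=h_x(g)-2Q(g,d).
\end{equation}
Part (a) of the next lemma is the usual pipage rounding argument \cite{AS04}.

\begin{lemma}\label{lem:basic}
Let $f$ be $k$-admissible with a unique maximizer $x^*$ on $X$.
Put $\omega=h_{x^*}$ and $D=P-x^*$.
\begin{enumerate}
\item[(a)] $Q(d)\le\omega(d)$ for every $d\in D$.
\item[(b)] $\omega(g)\ge f(x^*)-f(x^*+g)>0$ for every $g\in\calG\cap D$.
\item[(c)] Every $d\in D$ can be written as $\sum_{j=1}^r t_jg_j$ with $t_j>0$ and $g_j\in\calG\cap D$, in such a way that $\sum_j z_jt_jg_j\in D$ for all $z\in[0,1]^r$.
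\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ maximize $f$ on $P$, with as few fractional coordinates as possible.
If $y\notin X$, then $y$ is not a vertex, so some circuit $g$ is supported on its fractional coordinates.
The function $t\mapsto f(y+tg)$ is a convex quadratic with a local maximum at $0$, so it is constant.
We can then move along $g$ until another coordinate becomes integral, a contradiction.
Thus $x^*$ maximizes $f$ on $P$, and (a) follows from \eqref{eq:expand}.

Part (b) follows from \eqref{eq:expand}, since $Q(g)\ge0$ and $x^*+g\in X\setminus\{x^*\}$.

For (c), decompose $d$ into conforming circuits.
If such a circuit $g$ has $g_i=1$, then $d_i>0$ and so $x^*_i=0$.
If $g_i=-1$, then likewise $x^*_i=1$.
Hence $g\in D$.
Finally, each coordinate of $\sum_j z_jt_jg_j$ lies between $0$ and the corresponding coordinate of $d$.
\end{proof}

\paragraph{The ellipsoid method.}
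A \emph{separation oracle} for a point $x^*\in\{0,1\}^n$ takes a rational vector $y$.
It accepts if $y=x^*$, and otherwise returns a rational vector $a$ with $\ip{a,x^*}<\ip{a,y}$.
We use the following special case of the ellipsoid method for rational polyhedra, which does not require full dimension.

\begin{theorem}[{\cite[Section 6.4]{GLS88}}]\label{thm:gls}
There is a deterministic algorithm that, given $n$ and a separation oracle for $x^*\in\{0,1\}^n$, finds $x^*$ in oracle-polynomial time.
In particular, if the oracle runs in time polynomial in $N\ge n$ and in the length of its query, the total time is polynomial in $N$.
\end{theorem}

\section{Algorithm and Analysis}

\subsection{Finding an exact optimum}

\begin{theorem}\label{thm:main}
Given $A$, $b$, the list $\calG$ of circuits, and a $k$-admissible $f$ with rational coefficients, a maximizer of $f$ on $X$ can be found deterministically in time $N^{O(k^2\log k)}$.
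Here $N$ includes the length of the list $\calG$.
\end{theorem}

We first deduce the optimization results of the introduction.

\begin{proof}[Proof of Theorems~\ref{thm:cube}, \ref{thm:maxcut} and \ref{thm:csp}]
If $A$ has no rows, the circuits are the unit coordinate vectors and their negatives.
The condition $Q(g)\ge0$ then says that the diagonal is nonnegative.
This gives Theorem~\ref{thm:cube}.

The cut with indicator vector $x$ has weight $-x^\top Wx+(W\one)^\top x$, which gives the first part of Theorem~\ref{thm:maxcut}.
To prescribe the sizes, take $A=\one^\top$.
A circuit is now the difference of the $i$th and $j$th coordinate vectors, and the form $-W$ takes the value $2W_{ij}\ge0$ on it.

For Theorem~\ref{thm:csp}, use indicator variables $x_{i,a}$ with constraints $\sum_a x_{i,a}=1$.
The objective has quadratic part $M$.
There are at most $nq^2$ circuits.
Each is supported in one block, so $M$ vanishes on it.
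\end{proof}

We may assume $k\le\max\{n,2\}$. Set
\[
m=\lceil 3072\,(k+1)\ln(16(k+1))\rceil .
\]
For $B\ge2$, let $\calJ_B$ consist of the intervals $[a2^j,(a+1)2^j]$ that meet $[1,B]$, where $a,j$ are integers and $4k\le a<8k$.
There are $O(k\log B)$ of these intervals, and they cover $[1,B]$.
Moreover,
\begin{equation}\label{eq:interval}
|t'-t|\le \frac{t}{4k}\qquad\text{whenever $t$ and $t'$ lie in a common interval of $\calJ_B$.}
\end{equation}
A \emph{fingerprint} is a set $I\subseteq\calG$ of at most $km$ circuits, together with an interval $J_g\in\calJ_B$ for each $g\in I$.
The number of fingerprints is at most
\begin{equation}\label{eq:count}
\bigl(1+|\calG|\,|\calJ_B|\bigr)^{km}.
\end{equation}

\begin{algorithm}[Exact maximization]\label{alg}\leavevmode
\begin{enumerate}
\item Scale $Q$ and $c$ to be integral, and replace $f$ by $2^nf(x)+\sum_i2^{i-1}x_i$.
Using the new coefficients, set $B=2+2\sum_{i,j}|Q_{ij}|+\sum_i|c_i|$.
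\item For each fingerprint, form the polytope
\[
R=\{y\in P: h_y(g)\in J_g\text{ for all }g\in I\}.
\]
Run the algorithm of Theorem~\ref{thm:gls} with the following oracle, and abort the run if it exceeds its polynomial time bound.
\begin{enumerate}
\item If $y\notin R$, return the normal of a violated inequality of $R$.
\item Otherwise compute $\max_{z\in P}\ip{\nabla f(y),z-y}$ by linear programming.
Accept if this is $0$, and return $-\nabla f(y)$ if it is positive.
\end{enumerate}
\item Among the outputs that lie in $X$, return the one with the largest value of $f$.
\end{enumerate}
\end{algorithm}

The analysis rests on the following lemma, which holds for real coefficients.

\begin{lemma}[Pinning]\label{lem:pin}
Let $f$ be $k$-admissible with a unique maximizer $x^*$ on $X$.
There is a set $I$ of at most $km$ circuits, each satisfying $x^*+g\in X$, with the following property.
If $y\in P\setminus\{x^*\}$ and
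\begin{equation}\label{eq:pinned}
|h_y(g)-h_{x^*}(g)|\le\frac{h_{x^*}(g)}{4k}\qquad\text{for all }g\in I,
\end{equation}
then $\ip{\nabla f(y),x^*-y}>0$.
\end{lemma}

For its proof we keep the notation $\omega=h_{x^*}$ and $D=P-x^*$.
A vector $d\in D\setminus\{0\}$ is \emph{critical} if $2Q(d)\ge\omega(d)$.
We first replace a critical vector by a combination of few circuits.
This uses Theorem~\ref{thm:sparse}, a statement about matrices that is proved independently in Section~\ref{sec:sparse}.

\begin{lemma}[Sparse witness]\label{lem:witness}
Let $d$ be critical, let $s=\omega(d)$, and let $\ell_1,\dots,\ell_p$ be linear forms on $\R^n$ with $p\le k$.
There is a nonnegative combination $e$ of at most $m$ circuits from $\calG\cap D$ such that
\[
\omega(e)=s,\qquad Q(e)\ge s/4,\qquad \ell_i(e)=\ell_i(d)\quad(1\le i\le p).
\]
\end{lemma}

\begin{proof}
Write $d=\sum_{j=1}^r t_jg_j$ as in Lemma~\ref{lem:basic}(c), and put $u(z)=\sum_j z_jt_jg_j$ for $z\in\R^r$.
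By Lemma~\ref{lem:basic}(b), every $\omega(g_j)$ is positive, and so is $s$.
Let $H$ be the symmetric $r\times r$ matrix defined by
\[
H(z)=Q(u(z))+\omega(u(z))^2/s .
\]
Its diagonal is positive, because $Q(g_j)\ge0$.
Also $\ind_+(H)\le k+1$.

Let $\xi\in[-1,1]^r$.
The two vectors $(d\pm u(\xi))/2=u((\one\pm\xi)/2)$ lie in $D$.
Applying Lemma~\ref{lem:basic}(a) to both and adding gives
\[
\tfrac12\bigl(Q(d)+Q(u(\xi))\bigr)\le s .
\]
Since $Q(d)\ge0$, we get $Q(u(\xi))\le2s$.
Also $|\omega(u(\xi))|\le s$, so $H(\xi)\le3s$.

Apply Theorem~\ref{thm:sparse} to $H$, with $k+1$ in place of $k$ and with the linear forms $\omega\circ u$ and $\ell_i\circ u$.
There are at most $k+1$ forms, and $m\ge4(k+3)$.
We obtain a vector $z\ge0$ with at most $m$ nonzero entries such that $e=u(z)$ satisfies $\omega(e)=s$, $\ell_i(e)=\ell_i(d)$, and
\[
Q(e)+s\ \ge\ Q(d)+s-\frac{256(k+1)\ln(16(k+1))}{m}\cdot3s\ \ge\ Q(d)+s-\frac s4 .
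\]
As $Q(d)\ge s/2$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pin}]
By Lemma~\ref{lem:basic}(b) and (c), there is $\gamma>0$ with $\omega(d)\ge\gamma\|d\|$ on $D$.
Since $Q(d)=O(\|d\|^2)$, the critical vectors are bounded away from $0$.
They therefore form a compact set $C_0$.

We construct compact sets $C_0\supseteq C_1\supseteq\cdots$.
Suppose $a\le k+1$ and $C_{a-1}\ne\emptyset$.
Choose $d_a\in C_{a-1}$ minimizing $\omega$, and put $s_a=\omega(d_a)$.
Apply Lemma~\ref{lem:witness} to $d_a$ and the forms $Q(e_b,\cdot)$ for $b<a$.
This gives a vector $e_a$, which is a nonnegative combination of a set $I_a\subseteq\calG\cap D$ of at most $m$ circuits.
Define
\[
C_a=\Bigl\{d\in C_{a-1}: |Q(g,d)|\le\frac{\omega(g)}{8k}\text{ for all }g\in I_a\Bigr\}.
\]
The sets are nested, so $s_1\le s_2\le\cdots$.
Summing the defining inequalities with the coefficients of $e_a$ shows that
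\[
|Q(e_a,d)|\le\frac{\omega(e_a)}{8k}=\frac{s_a}{8k}\qquad\text{for all }d\in C_a .
\]
For $b<a$ we have $d_a\in C_b$, and hence
\[
|Q(e_b,e_a)|=|Q(e_b,d_a)|\le\frac{s_b}{8k}\le\frac{\sqrt{s_as_b}}{8k}.
\]

Suppose the construction produces $e_1,\dots,e_{k+1}$.
The matrix $\bigl(Q(e_a,e_b)/\sqrt{s_as_b}\bigr)_{a,b\le k+1}$ has diagonal entries at least $1/4$.
In each row, the absolute values of the other entries sum to at most $1/8$.
The matrix is therefore positive definite, which contradicts $\ind_+(Q)\le k$.
So $C_a=\emptyset$ for some $a\le k$, and we take $I=I_1\cup\dots\cup I_a$.

Let $y=x^*+d\in P\setminus\{x^*\}$ satisfy \eqref{eq:pinned}.
By \eqref{eq:expand}, $|Q(g,d)|\le\omega(g)/(8k)$ for all $g\in I$.
Since $C_a$ is empty, $d$ is not critical, and
\[
\ip{\nabla f(y),x^*-y}=h_y(d)=\omega(d)-2Q(d)>0. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After Step~1 of Algorithm~\ref{alg}, the function $f$ is still $k$-admissible and takes distinct integer values on $X$.
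Its unique maximizer $x^*$ also maximizes the original objective.

Let $I$ be given by Lemma~\ref{lem:pin}.
For $g\in I$, Lemma~\ref{lem:basic}(b) and the choice of $B$ give $1\le h_{x^*}(g)\le B$.
Choose $J_g\in\calJ_B$ containing $h_{x^*}(g)$, and consider the run for this fingerprint.
Then $x^*\in R$, so Step~2(a) answers correctly.
The oracle accepts $x^*$, because $h_{x^*}\ge0$ on $P-x^*$.
Every other $y\in R$ satisfies \eqref{eq:pinned} by \eqref{eq:interval}, and so $\ip{\nabla f(y),x^*-y}>0$.
Such a point is not accepted, and $-\nabla f(y)$ separates it from $x^*$.
The oracle is thus a separation oracle for $x^*$, and this run outputs $x^*$.
No other run can output a better point of $X$.

Each run takes polynomial time, and $\log B$ is polynomial in $N$.
By \eqref{eq:count}, there are $N^{O(km)}=N^{O(k^2\log k)}$ runs.
\end{proof}

\subsection{Bounding the mean-field error}

We now consider a weighted 2CSP, encoded as in the proof of Theorem~\ref{thm:csp}.
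Thus $X\subseteq\{0,1\}^{nq}$ is the set of assignments, $P$ is a product of $n$ simplices, and $f(x)=M(x)+c^\top x$.
We may assume $k\le nq$.
The diagonal blocks of $M$ vanish, so the product distribution with mean $y\in P$ has expected objective $f(y)$.
With $\eta(t)=-t\ln t$, it follows that
\[
F^*=\max_{y\in P}F(y),\qquad F(y)=f(y)+\sum_{i,a}\eta(y_{i,a}).
\]
We use the Gibbs variational principle: for nonempty $C\subseteq X$, the quantity $\ln\sum_{x\in C}e^{f(x)}$ is the maximum of $\E_\nu f+\Ent(\nu)$ over all distributions $\nu$ on $C$.

Put $\Delta=nq$ and $K=(n+1)(\Delta+1)$, and let $S=\{x\in X: f(x)\ge\max_Xf-\Delta\}$.

\begin{lemma}\label{lem:classes}
The set $S$ can be partitioned into $(nq\log w)^{O(k^2\log k)}$ classes such that $|M(x-y)|\le K$ whenever $x$ and $y$ are in the same class.
\end{lemma}

\begin{proof}
For $x\in S$, define the $k$-admissible function $f_x(z)=f(z)+(\Delta+1)\ip{x,z}$.
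For $z\in X$, the number $n-\ip{x,z}$ counts the variables on which $x$ and $z$ differ.
Hence
\begin{equation}\label{eq:gap}
f_x(x)-f_x(z)\ge1\quad(z\in X\setminus\{x\}),\qquad f_x(x)-f_x(z)\le K\quad(z\in S).
\end{equation}
Let $\omega_x$ be the field of $f_x$ at $x$, and let $h$ continue to denote the fields of $f$.
If $g$ is a circuit with $x+g\in X$, then $\ip{x,g}=-1$, so $\omega_x(g)=h_x(g)+\Delta+1$.
By \eqref{eq:gap} and Lemma~\ref{lem:basic}(b), this number lies in $[1,B]$ for some $B=\mathrm{poly}(nq)\cdot w$ independent of $x$ and $g$.

Assign to $x$ a fingerprint consisting of a set $I$ given by Lemma~\ref{lem:pin} for $f_x$, and intervals $J_g\ni\omega_x(g)$.
Partition $S$ according to these fingerprints.
The number of classes is bounded by \eqref{eq:count}.

Let $x\ne y$ have the same fingerprint, and put $d=y-x$.
For $g\in I$, both $\omega_x(g)$ and $\omega_y(g)$ lie in $J_g$, so
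\[
|h_y(g)-h_x(g)|=|\omega_y(g)-\omega_x(g)|\le\frac{\omega_x(g)}{4k}.
\]
The left side does not change when a linear term is added to $f$.
So $y$ satisfies \eqref{eq:pinned} for $f_x$, and Lemma~\ref{lem:pin} gives $\omega_x(d)>2M(d)$.
By \eqref{eq:expand} and \eqref{eq:gap}, $\omega_x(d)-M(d)\le K$.
These two inequalities give $M(d)<K$.
The second, together with $\omega_x(d)\ge0$, gives $M(d)\ge-K$.
\end{proof}

The bound $K$ does not depend on the weights.
We can therefore apply the net argument of \cite{AHRS25} inside each class.

\begin{lemma}\label{lem:net}
Each class in Lemma~\ref{lem:classes} can be partitioned into $(nq)^{O(k)}$ parts such that $M(x-y)\le1$ whenever $x$ and $y$ are in the same part.
\end{lemma}

\begin{proof}
Let $C$ be a class with at least two elements, and fix $x_0\in C$.
Let $r\le nq$ be the dimension of the span of $C-x_0$.
Choose $u_1,\dots,u_r\in C-x_0$ spanning a parallelepiped of maximum volume.
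By Cramer's rule, every $x\in C$ equals $x_0+\sum_i\alpha_i(x)u_i$ with $|\alpha_i(x)|\le1$.

Let $G_{ij}=M(u_i,u_j)=\frac12\bigl(M(u_i)+M(u_j)-M(u_i-u_j)\bigr)$.
Then $|G_{ij}|\le2K$ and $\ind_+(G)\le k$.
Taking the positive part of $G$, we get $G\preceq U^\top U$ for a $k\times r$ matrix $U$ with $\|U\|^2\le2Kr$.
The points $U\alpha(x)\in\R^k$ have norm at most $r\sqrt{2K}$.
They are covered by $(nq)^{O(k)}$ cubes of side $1/\sqrt k$.
If $U\alpha(x)$ and $U\alpha(y)$ lie in the same cube, then $M(x-y)\le\|U\alpha(x)-U\alpha(y)\|^2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
The variational principle gives $F^*\le\ln Z$.
For the other direction, let $C$ be one of the parts from Lemma~\ref{lem:net}, and let $\nu$ be any distribution on $C$.
Let $\bar x\in P$ be its mean, and let $x,x'$ be independent samples from it.
Then
\[
\E_\nu f=f(\bar x)+\tfrac12\E\, M(x-x')\le f(\bar x)+\tfrac12 .
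\]
By subadditivity of entropy, $\Ent(\nu)\le\sum_{i,a}\eta(\bar x_{i,a})$.
Hence $\sum_{x\in C}e^{f(x)}\le e^{F^*+1/2}$.

The assignments outside $S$ contribute at most $q^ne^{-\Delta}e^{\max_Xf}\le e^{\max_Xf}$ to $Z$.
So $S$ contributes at least half of $Z$.
Summing over all parts gives $Z\le(nq\log w)^{O(k^2\log k)}e^{F^*}$.
\end{proof}

\subsection{Counting and sampling}

The function $F$ is not quadratic, but we can express its entropy term through linear terms in additional variables.

\begin{lemma}\label{lem:compute}
Under the hypotheses of Theorem~\ref{thm:count}, one can deterministically compute a rational number $\widehat F$ with $F^*-\ln(2nq)-2\le\widehat F\le F^*$ in time $N^{O(k^2\log k)}$.
\end{lemma}

\begin{proof}
Let $T=2nq\ge4$, and let $P_T$ be the set of points of $P$ whose coordinates are multiples of $1/T$.
Take $y\in P$.
By Fact~\ref{fact:tu} applied to the fractional parts, each block of $Ty$ is a convex combination of integer vectors with sum $T$, obtained by rounding each coordinate up or down.
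Round the blocks independently according to these combinations.
This gives a random point of $P_T$ with expected objective $f(y)$.
We have $|\eta(t)-\eta(t')|\le\eta(1/T)$ for $t,t'\in[0,1]$ with $|t-t'|\le1/T$.
So the entropy term changes by at most $nq\,\eta(1/T)\le\ln T$, and $\max_{P_T}F\ge F^*-\ln T$.

Introduce binary variables $z_{i,a,t}$ for $t\in[T]$, subject to $\sum_{a,t}z_{i,a,t}=T$ for each $i$.
Put $y(z)_{i,a}=\frac1T\sum_tz_{i,a,t}$, and consider
\[
f(y(z))+\sum_{i,a,t}\gamma_tz_{i,a,t},\qquad \gamma_t=\eta(t/T)-\eta((t-1)/T).
\]
Since $\eta$ is concave, $\gamma_1\ge\dots\ge\gamma_T$.
For a given $y(z)$ it is therefore best to use the smallest indices $t$, and the maximum of this objective equals $\max_{P_T}F$.

The objective is $k$-admissible.
Indeed, its quadratic part is $M(y(z))$, and each circuit is a difference of two coordinate vectors with the same index $i$.
Round each $\gamma_t$ to a rational number within $1/(nT)$.
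A feasible $z$ has $nT$ ones, so the optimum changes by at most $1$.
Compute the new optimum by Theorem~\ref{thm:main} and subtract $1$.
\end{proof}

It remains to improve a polynomial approximation factor to $1+\eps$.
The argument is that of Sinclair and Jerrum \cite{SJ89}; we include it because our assignments are weighted.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Consider the tree of partial assignments $\sigma\in[q]^i$, $0\le i\le n$.
Let $Z(\sigma)$ be the sum of $e^f$ over the extensions of $\sigma$.
Fixing variables replaces $M$ by a principal submatrix and changes only the linear and constant terms.
Theorem~\ref{thm:mf} and Lemma~\ref{lem:compute} therefore give estimates with
\[
Z(\sigma)/\rho\le\widehat Z(\sigma)\le Z(\sigma),\qquad \rho=N^{O(k^2\log k)} .
\]
Each $\ln\widehat Z(\sigma)$ is rational and is computed deterministically in time $N^{O(k^2\log k)}$.
At the leaves we take $\widehat Z(\sigma)=Z(\sigma)$.

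Give the edge from $\sigma$ to its parent the weight $\widehat Z(\sigma)$.
The \emph{volume} of a set of vertices is the sum of their weighted degrees.
The whole tree has volume at most $2nZ$, and the subtree rooted at $\sigma$ has volume at most $2nZ(\sigma)$.
Consider the lazy random walk on this weighted tree.
In its stationary distribution, the root has mass at least $1/(2n\rho)$ and the leaves have total mass at least $1/(2n)$.
Conditioned on the leaves, the stationary distribution is exactly the Gibbs distribution.

Let $V$ be a set of vertices that does not contain the root.
It is covered by the subtrees rooted at those $\sigma\in V$ with no proper ancestor in $V$.
Each such subtree has volume at most $2n\rho\widehat Z(\sigma)$, and the edge above it leaves $V$.
One side of every cut avoids the root, so the weighted tree has conductance at least $1/(2n\rho)$.
By the conductance bound on mixing \cite{SJ89}, the walk from the root is within total variation distance $\delta$ of stationarity after $O(n^2\rho^2\log(n\rho/\delta))$ steps.

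Take $\delta$ to be a sufficiently small multiple of $\eps/n$.
Run $O(n\log(2/\eps))$ independent walks, and output the first endpoint that is a leaf, or an arbitrary assignment if there is none.
The transition probabilities are normalized exponentials of rational numbers.
They can be computed to $t$ bits in time polynomial in $t$ and in the length of these numbers, so rounding contributes a negligible error.
This gives the sampler.

To estimate $Z$ we use the standard reduction to sampling \cite{JVV86}.
Fix the variables one at a time.
At step $i$, use samples from the current conditional distribution to choose a value whose conditional probability $p_i$ is at least $1/(2q)$, and to estimate $\ln p_i$ within $\eps/n$.
With $\mathrm{poly}(n,q,1/\eps)$ sufficiently accurate samples, all steps succeed with probability at least $3/4$.
The resulting assignment $\sigma$ satisfies $\ln Z=f(\sigma)-\sum_i\ln p_i$.
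\end{proof}

\section{Sparsification for Forms with Few Positive Eigenvalues}\label{sec:sparse}

This section proves the statement used in Lemma~\ref{lem:witness}.
It is an analogue of Maurey's approximate Carath\'eodory theorem \cite{Pis81} for indefinite forms, in which several linear forms are also preserved exactly.

\begin{theorem}\label{thm:sparse}
Let $H$ be a symmetric $r\times r$ matrix with positive diagonal and $\ind_+(H)\le k$, and put $\Gamma=\max_{\xi\in[-1,1]^r}H(\xi)$.
Let $\ell_1,\dots,\ell_p$ be linear forms on $\R^r$, and let $m\ge4(p+2)$ be an integer.
There is a vector $z\in\R^r_{\ge0}$ with at most $m$ nonzero entries such that $\ell_i(z)=\ell_i(\one)$ for all $i$ and
\[
H(z)\ge H(\one)-\frac{256\,k\ln(16k)}{m}\,\Gamma .
\]
\end{theorem}

We first bound the negative part of $H$ in terms of $\Gamma$.
The rescaling below is in the spirit of those of Lewis \cite{Lew78} and Forster \cite{For02}.
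The truncation of a Gaussian vector follows \cite{CW04}.

\begin{lemma}\label{lem:scale}
For $H$ and $\Gamma$ as in Theorem~\ref{thm:sparse}, there are a probability vector $\mu\in\R^r$ with positive entries, a number $\Lambda\le16k\ln(16k)\Gamma$, and vectors $v_1,\dots,v_r$ with $\|v_j\|^2\le\Lambda$, such that
\[
H(z)\ge-\Bigl\|\sum_j\mu_jz_jv_j\Bigr\|^2\qquad\text{for all }z\in\R^r .
\]
\end{lemma}

\begin{proof}
For a vector $\mu$ with positive entries, let $H_\mu$ have entries $H_{ij}/\sqrt{\mu_i\mu_j}$.
Let $\Lambda(\mu)$ be the sum of the positive eigenvalues of $H_\mu$.
We have $\Lambda(\mu)\ge\Tr H_\mu=\sum_jH_{jj}/\mu_j$, which tends to infinity at the boundary of the probability simplex.
So $\Lambda(\cdot)$ attains a minimum $\Lambda>0$ at a probability vector $\mu$ with positive entries.
Write $H_\mu=H^+-H^-$ for the decomposition into positive and negative parts, so that $H^\pm\succeq0$ and $H^+H^-=0$.

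All the rescaled matrices are congruent to $H$, so they have the same number of positive eigenvalues.
Near $\mu$, these eigenvalues are therefore separated from the rest of the spectrum.
Their sum is differentiable, with differential $\Tr(\Pi_+\,\mathrm dH_\mu)$, where $\Pi_+$ projects onto the positive eigenspace.
Let $E_j$ be the projection onto the $j$th coordinate.
Then $\partial H_\mu/\partial\mu_j=-(E_jH_\mu+H_\mu E_j)/(2\mu_j)$, and hence $\partial\Lambda/\partial\mu_j=-H^+_{jj}/\mu_j$.
At the minimum these partial derivatives are all equal.
Since $\Tr H^+=\Lambda$ and $H_{jj}>0$, we conclude that
\begin{equation}\label{eq:balanced}
H^-_{jj}\le H^+_{jj}=\Lambda\mu_j\qquad\text{for all }j .
\end{equation}
Choose vectors with $\ip{v_i,v_j}=H^-_{ij}/\sqrt{\mu_i\mu_j}$.
They satisfy $\|v_j\|^2\le\Lambda$, and the lower bound on $H(z)$ follows from $H_\mu\succeq-H^-$.

It remains to bound $\Lambda$.
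By \eqref{eq:balanced} and positive semidefiniteness, $|H^\pm_{ij}|\le\Lambda\sqrt{\mu_i\mu_j}$.
Thus $|H_{ij}|\le2\Lambda\mu_i\mu_j$, and $\sum_{i,j}|H_{ij}|\le2\Lambda$.
Let $y$ be a centered Gaussian vector with covariance $H^+$, and put $\xi_j=y_j/\sqrt{\Lambda\mu_j}$.
Each $\xi_j$ is a standard Gaussian.
As $H^+$ has rank at most $k$,
\[
\E H(\xi)=\frac{\Tr(H_\mu H^+)}{\Lambda}=\frac{\Tr\bigl((H^+)^2\bigr)}{\Lambda}\ge\frac\Lambda k .
\]
Put $T=\sqrt{8\ln(16k)}$.
Let $\xi'_j=\xi_j$ if $|\xi_j|\le T$, and $\xi'_j=0$ otherwise.
Then
\[
\E(\xi_j-\xi'_j)^2\le e^{-T^2/4}\,\E\bigl[\xi_j^2e^{\xi_j^2/4}\bigr]=2^{3/2}e^{-T^2/4}\le\frac1{(8k)^2}.
\]
Write $\xi_i\xi_j-\xi'_i\xi'_j=(\xi_i-\xi'_i)\xi_j+\xi'_i(\xi_j-\xi'_j)$.
By Cauchy--Schwarz, $|\E\xi_i\xi_j-\E\xi'_i\xi'_j|\le1/(4k)$.
Since $\xi'/T\in[-1,1]^r$,
\[
T^2\Gamma\ge\E H(\xi')\ge\frac\Lambda k-\frac{2\Lambda}{4k}=\frac{\Lambda}{2k}.
\]
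This is the required bound $\Lambda\le16k\ln(16k)\Gamma$.
\end{proof}

We now remove coordinates one at a time while staying in the kernel of the constraints, as in the Beck--Fiala method \cite{BF81}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Take $\mu$, $\Lambda$ and $v_j$ from Lemma~\ref{lem:scale}, and change variables to $\nu_j=\mu_jz_j$.
In the new variables, write $\widehat H$ for the quadratic form and $\widehat\ell_i$ for the linear forms.
Then $\widehat H(\delta)\ge-\|\sum_j\delta_jv_j\|^2$ for every $\delta$.
We start from $\nu=\mu$, which corresponds to $z=\one$, and keep $\nu$ a probability vector throughout.

Suppose $\nu$ has $t>m$ positive coordinates.
Let $J$ index the $\lceil t/2\rceil$ smallest of them, so that $\nu_j\le2/t$ for $j\in J$.
Consider the subspace of vectors $\delta\in\R^J$, extended by zeros, that satisfy
\[
\sum_j\delta_j=0,\qquad \widehat H(\nu,\delta)=0,\qquad \widehat\ell_i(\delta)=0\quad(1\le i\le p).
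\]
Its dimension is at least $|J|-p-2\ge|J|/2$.
Let $\Pi$ be the orthogonal projection of $\R^J$ onto this subspace, with columns $\pi_j$.
Let $V$ be the matrix with columns $v_j$, $j\in J$.
Then
\[
\sum_{j\in J}\|V\pi_j\|^2=\|V\Pi\|_F^2\le\|V\|_F^2\le\Lambda|J|,
\qquad
\sum_{j\in J}\Pi_{jj}^2\ge\frac{(\Tr\Pi)^2}{|J|}\ge\frac{|J|}4 .
\]
So some $j\in J$ has $\Pi_{jj}>0$ and $\|V\pi_j\|^2\le4\Lambda\Pi_{jj}^2$.
The vector $\delta=-\nu_j\pi_j/\Pi_{jj}$ lies in the subspace and satisfies
\[
\delta_j=-\nu_j,\qquad \widehat H(\delta)\ge-\|V\delta\|^2\ge-4\Lambda\nu_j^2\ge-\frac{16\Lambda}{t^2}.
\]

Let $\theta\in(0,1]$ be the largest number with $\nu+\theta\delta\ge0$, and replace $\nu$ by $\nu+\theta\delta$.
The result is a probability vector with smaller support and the same values of all $\widehat\ell_i$.
Because $\widehat H(\nu,\delta)=0$, the value of $\widehat H$ falls by at most $16\Lambda/t^2$.

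Repeat until the support has size at most $m$.
Each value of $t$ occurs at most once, so the total loss is at most
\[
\sum_{t>m}\frac{16\Lambda}{t^2}\le\frac{16\Lambda}{m}\le\frac{256\,k\ln(16k)}{m}\,\Gamma . \qedhere
\]
\end{proof}

\end{document}
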